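\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}

\title[The Corvaja--Zannier theorem in positive characteristic]{The Corvaja--Zannier theorem for constant surfaces in positive characteristic}
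\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a surface of characteristic $p>0$ whose boundary is big and large in the sense of Levin.
We prove that the degree of a curve on $U$ is bounded linearly in terms of its Euler characteristic if and only if $U$ is not dominated by a product of two curves.
As a corollary, the Lang--Vojta bound holds in every positive characteristic on the complement of five or more ample divisors in general position whose numerical classes span a space of dimension at least three.
When $U$ is defined over a finite field, the same criterion decides the potential density of its integral points over global function fields.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the Lang--Vojta conjecture predicts that the integral points on a variety of log general type are not Zariski dense.
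Corvaja and Zannier (\cite{CZ04}) proved this for a wide class of surfaces by means of Schmidt's subspace theorem.
Levin (\cite{Lev}) and Autissier (\cite{Aut}) developed the method, which applies in particular to the complement of any four ample divisors of which no three meet.
Over function fields of characteristic zero, it bounds the degree of a curve linearly in terms of its Euler characteristic (see \cite{Wan04} and \cite{RTW}).

This paper concerns the same problem in characteristic $p>0$, where the subspace theorem and even Roth's theorem are false (\cite{Mah}).
Let $k$ be an algebraically closed field of characteristic $p$, $X$ be a normal projective surface over $k$ with an ample divisor $H$, and $D \subsetneq X$ be a closed subset.
Set $U:=X \setminus D$.
For an integral curve $\Gamma \subseteq X$ meeting $U$, with normalization $f \colon C \to X$, we put
\[
\chi^+(\Gamma) := \max \{ 1,\ 2g(C)-2+\# f^{-1}(D) \}.
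\]
We say that $U$ satisfies the \emph{Lang--Vojta bound} if there is a constant $c$ such that
\[
H \cdot \Gamma \le c\, \chi^+(\Gamma)
\]
for all such curves $\Gamma$.
We call effective divisors $D_1, \dots, D_r$ on $X$ \emph{in general position} if no three of them have a common point.

\begin{ques}\label{intro ques}
Let $X$ be smooth and $D$ be the union of $r \ge 4$ ample divisors in general position.
When does $U$ satisfy the Lang--Vojta bound?
\end{ques}

The Frobenius morphism gives an obstruction.
We say that $U$ is \emph{dominated by a product} if there is a dominant morphism $B_1 \times B_2 \to U$, possibly inseparable, where $B_1$ and $B_2$ are smooth curves which need not be complete (cf.\ \cite{Sch} for the birational notion).
Graphs of Frobenius on $B_1 \times B_2$ then violate the bound.
This occurs for every $r$: the symmetric square of $\PP^1 \setminus \{ r \text{ points} \}$ is the complement of $r$ lines in general position in $\PP^2$.

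Earlier results on the Lang--Vojta conjecture in characteristic $p$ include those based on maps to semiabelian varieties (\cite{Hru}, \cite{CZ13}) and on the ampleness of the cotangent bundle (\cite{GR}).
To our knowledge, Question \ref{intro ques} has remained open.
We show that domination by a product is the only obstruction, and that a simple numerical condition rules it out.

\begin{thm}[Corollary \ref{ample LV}]\label{intro ample}
Let $X$ be a smooth projective surface over $k$ and $D_1, \dots, D_r$ be effective ample divisors in general position whose classes span a subspace of $N^1(X)_\R$ of dimension at least three.
Assume that $r \ge 5$, or that $r=4$ and no component of any $D_i$ is a rational curve.
Then $X \setminus \bigcup_i D_i$ satisfies the Lang--Vojta bound.
\end{thm}

There is no restriction on $p$ or on the singularities of the $D_i$.
If $X$ is rational and the $D_i$ are irreducible with linearly independent classes, then every morphism from $U$ to a semiabelian variety is constant, so the Mordell--Lang theorem gives no information on $U$.

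The general result is stated for \emph{large} boundaries (Definition \ref{def large}).
This is Levin's formulation of the condition under which the method of Corvaja and Zannier works.
It holds in the situation of Question \ref{intro ques} (Proposition \ref{four ample}).

\begin{mainthm}[Theorem \ref{main}]
Let $X$ be a normal projective surface over $k$ and $D \subsetneq X$ be large.
Then $U=X \setminus D$ satisfies the Lang--Vojta bound if and only if $U$ is not dominated by a product.
\end{mainthm}

For integral points, this has the following consequence.

\begin{thm}[Corollary \ref{integral}]\label{intro integral}
In the situation of the Main Theorem, assume that $k=\overline{\F}_p$, and let $U_0$ be a model of $U$ over a finite field $\F$.
Then $U$ is dominated by a product if and only if $U_0(\sO_{K,S})$ is Zariski dense in $U_{0,K}$ for some global function field $K \supseteq \F$ and some non-empty finite set $S$ of places of $K$.
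\end{thm}

We deduce the Main Theorem from the next result.
It says that, for curves on most surfaces, the subspace theorem holds in the same form as in characteristic zero.

\begin{thm}[Theorem \ref{subspace}]\label{intro subspace}
Assume that $U$ is not dominated by a product and contains only finitely many complete curves of geometric genus one.
Let $L$ be a line bundle on $X$, $V \subseteq H^0(X,L)$ be a subspace of dimension $N \ge 1$, and $\fB$ be a non-empty finite set of bases of $V$.
Then there is a constant $c$ such that
\[
\sum_{v \in S} \max_{B \in \fB} \sum_{s \in B} \ord_v f^*s \le N \deg f^*L + c \max\{1,\ 2g(C)-2+\#S\}
\]
whenever $f \colon C \to X$ is the normalization of a curve on which none of these sections $s$ vanishes identically, and $S \subseteq C$ is a finite set containing $f^{-1}(D)$.
\end{thm}

The proof has two ingredients.
The first is that a curve which violates this inequality lies on a member of $|V|$ whose coefficients are $q$-th powers of functions of small degree, for a large power $q$ of $p$ (Proposition \ref{relation}).
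Linear dependence over $q$-th powers is a familiar alternative in arguments with Wronskians (\cite{GV}, \cite{Wan99}).
We obtain it, together with the degree bound, by rounding the orders of vanishing down to multiples of $q$ and applying the Riemann--Roch theorem.

The second ingredient, which is the main point, eliminates this alternative (Theorem \ref{frob seq}).
Given a sequence of counterexamples with $q \to \infty$, we pass to the generic member of the family containing them and take its stable model.
The curves of the sequence are tangent to the fibers of this model, so the relative log canonical bundle has small degree on them.
A positivity theorem of Keel (\cite{Kee}) then produces an isotrivial subfamily which covers $U$.
Differentiating a point of a curve defined over $p$-th powers goes back to the work of Samuel and Szpiro on the Mordell conjecture (\cite{Sam}, \cite{Szp}).

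All our results concern surfaces defined over the constant field.
We do not treat non-constant surfaces or varieties of higher dimension (see Question \ref{final}).

\section{Preliminaries}

Varieties are integral and, unless otherwise stated, defined over $k$.
The letter $C$, possibly decorated, denotes a smooth connected projective curve.
We keep the notation $X$, $H$, $D$ and $U$ of the introduction.

\subsection{Degrees of curves}

In this subsection, we collect some elementary estimates.

Let $K=k(C)$ and $q$ be a power of $p$.
We denote by $C^{(q)}$ the curve with function field $K^q$, and by $F \colon C \to C^{(q)}$ the morphism given by $K^q \subseteq K$.
The two curves have the same genus, and $F$ is bijective of degree $q$.
Every finite purely inseparable morphism from $C$ to a smooth curve is of this form (\cite[IV.2.5]{Har}).

If $\pi$ is a rational map between projective varieties and the image of $w \colon C \to W$ meets the domain of $\pi$, then $\pi \circ w$ denotes the morphism on $C$ extending the composite.

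\begin{lem}\label{degree}
Let $W$ be a projective variety.
\begin{enumerate}
\item Let $\Lambda$ be a big $\Q$-line bundle on $W$, $\pi \colon W \dashrightarrow W'$ be a rational map to a projective variety, and $A'$ be a line bundle on $W'$.
There are a constant $c>0$ and a dense open subset $W^\circ$ of the domain of $\pi$ such that
\[
\deg (\pi \circ w)^* A' \le c \deg w^*\Lambda
\]
for every $w \colon C \to W$ whose image meets $W^\circ$.
\item Let $A$ be an ample line bundle on $W$ and $W^\circ \subseteq W$ be a dense open subset.
There is a constant $c$ such that $\# w^{-1}(W \setminus W^\circ) \le c \deg w^*A$ for every $w \colon C \to W$ whose image meets $W^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $\widetilde{W}$ be the normalization of the closure of the graph of $\pi$.
By Kodaira's lemma, the pullback of $c\Lambda-A'$ to $\widetilde{W}$ has a non-zero section for some $c>0$.
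Take an open subset $W^\circ$ over which $\widetilde{W} \to W$ is an isomorphism and this section has no zero.

For (2), choose $c$ so that the ideal of $W \setminus W^\circ$ twisted by $A^{\otimes c}$ is globally generated.
One of its sections does not vanish identically along $w$, and we count its zeros.
\end{proof}

\begin{lem}\label{lifting}
Let $\alpha \colon T' \to T$ be a surjective generically finite morphism of degree $d$ between projective varieties with ample line bundles $A'$ and $A$.
There are a constant $c$ and a dense open subset $T^\circ \subseteq T$ with the following property.
Let $u \colon C \to T$ be a morphism whose image meets $T^\circ$.
Let $k(C')$ be the residue field of a point of $\Spec k(C) \times_T T'$, and $\tau \colon C' \to T'$ be the induced morphism.
Then
\[
[k(C'):k(C)] \le d, \quad \deg \tau^*A' \le c \deg u^*A, \quad g(C') \le d\, g(C)+c \deg u^*A.
\]
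\end{lem}

\begin{proof}
Choose $T^\circ$ affine so that $\alpha$ is finite over $T^\circ$ and $\sO(\alpha^{-1}(T^\circ))$ is a free $\sO(T^\circ)$-module with basis $\theta_1, \dots, \theta_d$.
The functions $\theta_j \circ \tau$ span $k(C')$ over $k(C)$, so $e:=[k(C'):k(C)] \le d$.

The bundle $\alpha^*A$ is big.
We apply Lemma \ref{degree} (1) to the identity of $T'$ and to the maps $\theta_j \colon T' \dashrightarrow \PP^1$.
After shrinking $T^\circ$, both $\deg \tau^*A'$ and the degrees of the polar divisors of the $\theta_j \circ \tau$ are at most a constant times $\deg u^*A$.

Let $b \colon C' \to C$ be the natural morphism and $E$ be the pushforward by $b$ of the sum of these polar divisors.
A basis of $k(C')$ over $k(C)$ chosen among the $\theta_j \circ \tau$ gives an injection $\sO_C(-E)^{\oplus e} \to b_*\sO_{C'}$ with cokernel of finite length.
Hence $1-g(C') \ge e(1-g(C)-\deg E)$, and so $g(C') \le d(g(C)+\deg E)$.
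\end{proof}

\subsection{Stable pointed curves}

In this subsection, we state the facts on moduli of curves that we use.

Let $2g-2+m>0$.
The stack of stable $m$-pointed curves of genus $g$ is a proper Deligne--Mumford stack with projective coarse space $\Mbar_{g,m}$, and its universal curve is the stack of stable $(m+1)$-pointed curves (\cite{DM}, \cite{Knu}).
By properness and Chow's lemma, a smooth $m$-pointed curve of genus $g$ over the function field of a projective variety extends to a stable pointed curve over some projective alteration of that variety.
Every stable pointed curve $(\sY \to T; \sigma_1, \dots, \sigma_m)$ has a classifying morphism $\rho \colon \sY \to \Mbar_{g,m+1}$.
It sends an unmarked point $y$ of a smooth fiber $\sY_t$ to the class of $(\sY_t; \sigma_1(t), \dots, \sigma_m(t), y)$.

\begin{thm}[{\cite[Theorem 0.4]{Kee}}]\label{keel}
Let $\psi$ be the $\Q$-line bundle on $\Mbar_{g,m+1}$ given by the relative log dualizing sheaf of the universal curve, so that
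\[
\rho^*\psi = \omega_{\sY/T}(\sigma_1+\cdots+\sigma_m)
\]
for every stable pointed curve.
Then $\psi$ is nef, and its exceptional locus lies in the boundary.
In particular, $\psi$ is big on every subvariety which meets the locus $M_{g,m+1}$ of smooth pointed curves.
\end{thm}

\subsection{Large boundaries}

In this subsection, we recall Levin's condition, to which we add the requirement of bigness.

\begin{defn}[cf.\ \cite{Lev}]\label{def large}
We say that $D$ is \emph{large} if it is the support of a big effective Cartier divisor $L$ with the following property.
Set $N:=h^0(X,L)$.
For every closed point $x \in D$, there is a basis $B$ of $H^0(X,L)$ such that
\[
\sum_{s \in B} \Div(s)-NL
\]
has positive coefficient along every component of $D$ containing $x$.
\end{defn}

\begin{lem}\label{large bases}
Let $D$ be large, with $L$ and $N$ as above.
There are a number $\delta>0$ and a finite set $\fB$ of bases of $H^0(X,L)$ such that
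\[
\max_{B \in \fB} \sum_{s \in B} \ord_v f^*s \ge (N+\delta) \ord_v f^*L
\]
for every $f \colon C \to X$ whose image meets $U$ and every $v \in f^{-1}(D)$.
\end{lem}

\begin{proof}
The condition on $B$ in Definition \ref{def large} depends only on the set of components of $D$ through $x$, so finitely many bases suffice.
Let $a$ be the largest coefficient of $L$.
The Cartier divisor $a\sum_{s \in B}\Div(s)-(aN+1)L$ has non-negative coefficient along every prime divisor through $x$.
Since $X$ is normal, it is effective near $x$.
Thus $\delta:=1/a$ works.
\end{proof}

The next result is due to Levin (\cite{Lev}).
We reproduce Autissier's argument (\cite{Aut}, see also \cite{Bil}) to make clear that it is valid in characteristic $p$.

\begin{prop}\label{four ample}
Let $X$ be smooth and $D_1, \dots, D_r$ be $r \ge 4$ effective ample divisors in general position.
Then no two of them have a common component, and their union is large.
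\end{prop}

\begin{proof}
A common component of two of the divisors would meet a third one by ampleness.

For $a \in \R_{\ge 0}^r$, set $L_0:=\sum a_iD_i$.
The function $a_1 \cdots a_r/(L_0^2)^{r/2}$ is homogeneous of degree zero, is continuous on the simplex $\sum a_i=1$, and vanishes on its boundary.
At a point where it is maximal, we have $a_i (L_0 \cdot D_i)=L_0^2/r$ for all $i$.
Put
\[
b_i:=\frac{L_0^2}{2L_0 \cdot D_i}, \qquad
\beta_i:=\frac{1}{L_0^2}\int_0^{b_i}(L_0-xD_i)^2\,dx=\frac{b_i}{2}+\frac{b_i^3D_i^2}{3L_0^2}.
\]
At that point $b_i=ra_i/2 \ge 2a_i$, and hence $\beta_i>a_i$ for all $i$.
These inequalities are open and homogeneous in $a$, so they hold for some positive integers $a_i$, which we now fix.

For $0 \le j \le b_in$, we have $(nL_0-jD_i)\cdot L_0 \ge nL_0^2/2$.
By Serre duality, $h^2(nL_0-jD_i)=0$ for all these $j$ once $n$ is large.
The Riemann--Roch theorem gives
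\[
\sum_{j \ge 1}h^0(nL_0-jD_i) \ge \frac{\beta_iL_0^2}{2}n^3-O(n^2) > na_i\, h^0(nL_0)
\]
for $n \gg 0$.
Fix such an $n$ and set $L:=nL_0$.

A point $x \in D$ lies on at most two of the $D_i$.
Two filtrations of a vector space have a common adapted basis.
Hence there is a basis $B$ of $H^0(X,L)$ adapted to the filtration $\{H^0(X,L-jD_i)\}_j$ for each $D_i$ through $x$.
For these $i$, we have $\sum_{s \in B}\Div(s) \ge (na_i h^0(L)+1)D_i$, which is the required property.
\end{proof}

\section{Linear relations over $q$-th powers}

In this section, we show that a curve which violates the inequality of Theorem \ref{intro subspace} satisfies a linear relation whose coefficients are $q$-th powers (Proposition \ref{relation}).

Let $L$, $V$, $N$ and $\fB$ be as in Theorem \ref{intro subspace}.
We denote by $|V|$ the projective space of lines in $V$, and set
\[
\sI_V:=\{([s],x) \in |V| \times X \mid s(x)=0\}.
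\]

\begin{defn}
A morphism $f \colon C \to X$ is \emph{admissible} if $f^*s \ne 0$ for every $B \in \fB$ and $s \in B$.
For such $f$ and a finite set $S \subseteq C$, we define
\[
m_S(f):=\sum_{v \in S}\max_{B \in \fB}\sum_{s \in B}\ord_v f^*s.
\]
\end{defn}

For an admissible $f$, each $f^*s$ has exactly $\deg f^*L$ zeros.
Therefore
\begin{equation}\label{trivial bound}
0 \le m_S(f) \le N \cdot \#\fB \cdot \deg f^*L \le c_0 \deg f^*H,
\end{equation}
where $c_0$ does not depend on $f$ or $S$.

\begin{prop}\label{relation}
Let $f \colon C \to X$ be admissible, $S \subseteq C$ be a finite set, and $q$ be a power of $p$.
Assume that
\[
m_S(f)-N\deg f^*L>Nq\,(g(C)+\#S).
\]
Then there is a morphism $u \colon C^{(q)} \to |V|$ such that $\deg u^*\sO(1) \le m_S(f)/q$ and the image of $(u \circ F,f) \colon C \to |V| \times X$ lies in $\sI_V$.
\end{prop}

\begin{proof}
Set $K:=k(C)$, $C':=C^{(q)}$ and $\ell:=\deg f^*L \ge 0$.
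For $v \in S$, choose a basis $B_v \in \fB$ attaining the maximum, and put $e_{v,s}:=\ord_v f^*s$ for $s \in B_v$.

We define a vector bundle $\sE$ on $C'$ with generic fiber $V \otimes_k K^q$.
Outside $F(S)$ it is $V \otimes \sO_{C'}$.
For $v \in S$, its stalk at $F(v)$ consists of the sums $\sum_{s \in B_v}s \otimes a_s$ with
\[
\ord_{F(v)}(a_s) \ge -\lfloor e_{v,s}/q \rfloor.
\]
Then $\deg \sE \ge m_S(f)/q-N\#S$.
Moreover, $\sE \subseteq V \otimes \sO_{C'}(E)$ for an effective divisor $E$ of degree at most $m_S(f)/q$.
Since $F$ has ramification index $q$ at every point, the rule $s \otimes a \mapsto a f^*s$ defines a homomorphism $F^*\sE \to f^*L$.

Let $M$ be a line bundle on $C'$ of degree $\lfloor \ell/q \rfloor+1$.
By the Riemann--Roch theorem,
\[
\chi(C',\sE \otimes M^{-1}) \ge \frac{m_S(f)-N\ell}{q}-N(\#S+g(C))>0.
\]
Hence there is a non-zero homomorphism $M \to \sE$.
The saturation of the resulting map $M(-E) \to V \otimes \sO_{C'}$ defines a morphism $u \colon C' \to |V|$ with
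\[
\deg u^*\sO(1) \le \deg E-\deg M \le m_S(f)/q.
\]
The composite $F^*M \to F^*\sE \to f^*L$ is zero because $\deg F^*M>\ell$.
This means that $(u \circ F,f)$ maps the generic point of $C$ into $\sI_V$.
\end{proof}

\section{Frobenius sequences of curves}

In this section, we prove that infinitely many relations of the above kind force $U$ to be dominated by a product or to contain many curves of genus one (Theorem \ref{frob seq}).
For real numbers $a_i$ and $h_i>0$, the notation $a_i=o(h_i)$ means that $a_i/h_i \to 0$.

\begin{defn}\label{def frob}
Let $P$ be a projective variety with an ample line bundle $A$, and $\sI \subseteq P \times X$ be a closed subset whose fibers over $P$ have dimension at most one.
Let $\Gamma_i \subseteq X$ be an infinite sequence of distinct integral curves meeting $U$, with normalizations $f_i \colon C_i \to X$ and degrees $h_i:=H \cdot \Gamma_i$.
We call it a \emph{Frobenius sequence} if there are powers $q_i \to \infty$ of $p$ and morphisms $u_i \colon C_i^{(q_i)} \to P$ such that
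\begin{enumerate}
\item the image of $w_i:=(u_i \circ F,f_i) \colon C_i \to P \times X$ lies in $\sI$, and
\item $g(C_i)+\# f_i^{-1}(D)+\deg u_i^*A=o(h_i)$.
\end{enumerate}
\end{defn}

\begin{defn}
A \emph{covering family of type $(g,m)$} consists of a smooth projective family $\sY \to T$ of connected curves of genus $g$ over a variety, disjoint sections $\sigma_1, \dots, \sigma_m$, and a dominant morphism $\pi \colon \sY \to X$ such that
\begin{enumerate}
\item $\pi^{-1}(D)$ is, as a set, the union of the sections, and
\item $\pi$ maps each closed fiber birationally onto a curve in $X$.
\end{enumerate}
\end{defn}

The next lemma says that a general point of a covering family has only finitely many possible images in $X$ once its moduli are fixed.

\begin{lem}\label{moduli}
Assume that $U$ is not dominated by a product and contains only finitely many complete curves of geometric genus one.
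Then every covering family of type $(g,m)$ has the following properties.
\begin{enumerate}
\item $2g-2+m>0$.
\item Let $Z$ be the closure of the image of $(\rho,\pi) \colon \pi^{-1}(U) \to \Mbar_{g,m+1} \times X$.
Then the projection $Z \to \Mbar_{g,m+1}$ is generically finite onto its image.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\pi$ is dominant, the closed fibers have infinitely many distinct images in $X$.
This excludes $(g,m)=(1,0)$.

Suppose that $g=0$ and $m \le 2$.
Choose a smooth curve $B \to T$ passing through two points whose fibers have distinct images.
The variety $\sY \times_T B$ is irreducible and its image contains two distinct curves, so it dominates $X$.
After replacing $B$ by an open subset of a finite cover, the family becomes $\PP^1 \times B$, with the marked sections among $0$ and $\infty$.
We obtain a dominant morphism $\mathbb{G}_m \times B \to U$, contrary to the assumption.
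This proves (1).

Suppose that (2) fails.
Then some closed fiber of $\rho$ on $\pi^{-1}(U)$ has infinite image in $X$.
Hence there is a smooth curve $B \to \pi^{-1}(U)$ on which $\rho$ is constant and $\pi$ is not.
The family $\sY \times_T B \to B$ has $m+1$ disjoint sections, the last one being the tautological section.
All its closed fibers are isomorphic to one pointed curve $(Y_0;y_1,\dots,y_m,y)$.
The corresponding Isom scheme is of finite type and surjective over $B$.
After replacing $B$ by a smooth curve dominating it, we may therefore assume that the pointed family is trivial.
Now $\pi$ gives a morphism
\[
\Phi \colon Y_0 \times B \to X
\]
such that $\Phi^{-1}(D)=\{y_1,\dots,y_m\} \times B$ and $\Phi(y,\cdot)$ is not constant.

Since $U$ is not dominated by a product, the closure of the image of $\Phi$ is a curve $\Gamma$.
Each $\Phi(\cdot,b)$ is then a normalization of $\Gamma$.
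Any two of these maps differ by an automorphism of $Y_0$ which preserves the set $\{y_1,\dots,y_m\}$.
By (1), there are only finitely many such automorphisms.
Thus $\Phi(y,\cdot)$ takes finitely many values, a contradiction.
\end{proof}

\begin{thm}\label{frob seq}
Assume that $U$ is not dominated by a product and contains only finitely many complete curves of geometric genus one.
Then there is no Frobenius sequence.
\end{thm}

\begin{proof}
Suppose that there is one, with notation as in Definition \ref{def frob}.
Set $K_i:=k(C_i)$.
We pass freely to subsequences.

\smallskip
{\bf Step 1.}
We first arrange that the sequence is generic.
Let $W \subseteq \sI$ be a minimal closed subset containing $w_i(C_i)$ for infinitely many $i$, and keep only these $i$.
Then $W$ is irreducible, and every proper closed subset of $W$ contains $w_i(C_i)$ for only finitely many $i$.
We give $W$ the reduced structure.
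Since the curves $\Gamma_i$ are distinct, $W$ dominates $X$.
Let $T \subseteq P$ be the image of $W$.
Each $u_i$ maps into $T$, and its image meets any given dense open subset of $T$ for $i \gg 0$.

The field $K_i$ is generated over $k$ by the coordinates of $f_i$.
It is therefore the residue field of the point defined by $w_i$ in the fiber $\Spec K_i^{q_i} \times_T W$.
If $W \to T$ were generically finite, we would get $q_i=[K_i:K_i^{q_i}] \le [k(W):k(T)]$ for $i \gg 0$, contradicting $q_i \to \infty$.
Hence $\dim W=\dim T+1$.

\smallskip
{\bf Step 2.}
We next replace $W \to T$ by finitely many stable families.
There is a finite extension $E$ of $k(T)$ such that the normalization $Y$ of every irreducible component of $(\Spec E \times_T W)_{\mathrm{red}}$ is a smooth geometrically connected curve over $E$.
The generic point of $Y$ maps to that of $W$, and hence to that of $X$.
Thus the inverse image of $D$ in $Y$ is finite.
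After enlarging $E$, it consists of $E$-rational points, which we take as marked points.

The morphism $Y \to X_E$ is an immersion on a dense open subset.
Therefore each $Y$ spreads out to a covering family over a variety with function field $E$.
By Lemma \ref{moduli} (1), each $Y$ is a stable pointed curve.
After enlarging $E$ again, we obtain a projective alteration $T' \to T$ with $k(T')=E$ over which each $Y$ extends to a stable pointed curve $(\sY \to T';\sigma_1,\dots,\sigma_m)$.
Set $d:=[E:k(T)]$ and fix an ample line bundle $A'$ on $T'$.

Choose a dense open subset $T'_0 \subseteq T'$ over which each of these families restricts to a covering family $\sY_0 \to T'_0$ with a morphism $\sY_0 \to T'_0 \times_T W$.
We denote by $\pi \colon \sY_0 \to X$ the induced morphism.
The disjoint union of the $\sY_0$ maps to $(T' \times_T W)_{\mathrm{red}}$, and this map is an isomorphism over a neighborhood of the points lying above the generic point of $W$.
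As $T' \to T$ is proper, it is an isomorphism over the inverse image of a dense open subset $W^\circ \subseteq W$.

\smallskip
{\bf Step 3.}
In this step, we lift the curves to one of the stable families.
By Lemma \ref{lifting}, for $i \gg 0$ there are an extension $K_i'=k(C_i')$ of $K_i^{q_i}$ of degree at most $d$ and a lift $\tau_i \colon C_i' \to T'$ of $u_i$ such that
\begin{equation}\label{small base}
g(C_i')+\deg \tau_i^*A'=o(h_i).
\end{equation}
The field $K_i'$ is generated over $K_i^{q_i}$ by the coordinates of $\tau_i$.

Let $\widetilde{K}_i=k(\widetilde{C}_i)$ be a compositum of $K_i$ and $K_i'$ over $K_i^{q_i}$.
Then $[\widetilde{K}_i:K_i] \le d$, and $\widetilde{K}_i/K_i'$ is purely inseparable of degree at least $q_i/d$.
In particular, $g(\widetilde{C}_i)=g(C_i')$, and for $i \gg 0$ the morphism $\widetilde{C}_i \to C_i'$ is bijective with zero differential.

The pair $(\tau_i,w_i)$ defines a $\widetilde{K}_i$-point of $T' \times_T W$, which lies over $W^\circ$ for $i \gg 0$.
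It therefore lifts to one of the $\sY_0$.
We may assume that this is the same family for all $i$, and we obtain morphisms
\[
y_i \colon \widetilde{C}_i \to \sY.
\]
They have the following properties.
\begin{enumerate}
\item[(a)] The composite $\widetilde{C}_i \to \sY \to T'$ has zero differential, since it factors through $C_i'$.
\item[(b)] The differential of $y_i$ is not zero.
Indeed, the coordinates of $f_i$ and $\tau_i$ generate $\widetilde{K}_i$, so $y_i$ is birational onto its image.
\item[(c)] A proper closed subset of $\sY$ contains $y_i(\widetilde{C}_i)$ for only finitely many $i$.
Indeed, $\dim \sY=\dim W$, so its intersection with $\sY_0$ does not dominate $W$.
\end{enumerate}

\smallskip
{\bf Step 4.}
Set $\Lambda:=\omega_{\sY/T'}(\sigma_1+\cdots+\sigma_m)$.
In this step, we bound $\deg y_i^*\Lambda$ from above.
Let $\Sigma_i \subseteq \widetilde{C}_i$ be the set of points which $y_i$ does not map into $\pi^{-1}(U) \subseteq \sY_0$.
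Such a point lies over $\tau_i^{-1}(T' \setminus T_0')$ or over $f_i^{-1}(D)$.
By Lemma \ref{degree} (2) and \eqref{small base},
\[
\#\Sigma_i \le \#\tau_i^{-1}(T' \setminus T_0')+d \cdot \# f_i^{-1}(D)=o(h_i).
\]

By (a) and (b), the differential of $y_i$ factors through a non-zero homomorphism $y_i^*\Omega_{\sY/T'} \to \Omega_{\widetilde{C}_i/k}$.
At an unmarked smooth point of a fiber, we have $\Lambda=\Omega_{\sY/T'}$.
At a marked point or a node, $\Lambda$ is generated \'etale locally by $dz/z$.
Here $z$ is an equation of the marked section, or one of the coordinates in a local equation $zz'=a$ of the node, with $a$ a function on the base.
The generic point of $\widetilde{C}_i$ maps neither to a marked section nor to a singular fiber.
So the pullback of $z$ is not zero, and that of $dz/z$ has at most a simple pole.
We thus obtain a non-zero homomorphism $y_i^*\Lambda \to \Omega_{\widetilde{C}_i/k}(\Sigma_i)$.
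Consequently,
\begin{equation}\label{upper}
\deg y_i^*\Lambda \le 2g(\widetilde{C}_i)+\#\Sigma_i=o(h_i).
\end{equation}

\smallskip
{\bf Step 5.}
Finally, we bound $\deg y_i^*\Lambda$ from below.
Let $Z \subseteq \Mbar_{g,m+1} \times X$ be the variety attached to the covering family $\sY_0$ in Lemma \ref{moduli} (2).
It is generically finite over a subvariety of $\Mbar_{g,m+1}$ which meets $M_{g,m+1}$.
By Theorem \ref{keel}, the pullback of $\psi$ to $Z$ is big.
By (c), the image of $(\rho,\pi) \circ y_i \colon \widetilde{C}_i \to Z$ meets any given dense open subset of $Z$ for $i \gg 0$.
Lemma \ref{degree} (1), applied to the projection $Z \to X$, gives a constant $c>0$ such that
\[
h_i \le \deg(\pi \circ y_i)^*H \le c \deg (\rho \circ y_i)^*\psi=c\deg y_i^*\Lambda
\]
for $i \gg 0$.
This contradicts \eqref{upper}.
\end{proof}

\section{Proof of Main Theorem}

In this section, we combine Proposition \ref{relation} and Theorem \ref{frob seq} to prove the subspace theorem for surfaces (Theorem \ref{subspace}) and the Main Theorem (Theorem \ref{main}).
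We then give a numerical obstruction to domination by a product (Proposition \ref{criterion}).

\begin{thm}[Theorem \ref{intro subspace}]\label{subspace}
Assume that $U$ is not dominated by a product and contains only finitely many complete curves of geometric genus one.
Let $L$, $V$, $N$ and $\fB$ be as in Section 3.
Then there is a constant $c$ such that
\[
m_S(f) \le N\deg f^*L+c\max\{1,\ 2g(C)-2+\#S\}
\]
for every admissible $f \colon C \to X$ which is birational onto its image and every finite set $S \subseteq C$ containing $f^{-1}(D)$.
\end{thm}

\begin{proof}
Otherwise, for every $i \ge 1$ there are such $f_i \colon C_i \to X$ and $S_i$ with
\[
m_{S_i}(f_i)-N\deg f_i^*L>i\chi_i, \qquad \chi_i:=\max\{1,\ 2g(C_i)-2+\#S_i\}.
\]
Set $h_i:=\deg f_i^*H$.
By \eqref{trivial bound}, we have $i\chi_i \le c_0h_i$.
In particular $h_i \to \infty$, and after passing to a subsequence the curves $f_i(C_i)$ are distinct.
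We also have
\[
g(C_i)+\#S_i \le 3\chi_i=o(h_i).
\]

For $i \ge 3N$, let $q_i$ be the largest power of $p$ with $3Nq_i \le i$.
Then $q_i \to \infty$, and Proposition \ref{relation} applies to $f_i$, $S_i$ and $q_i$.
It gives $u_i \colon C_i^{(q_i)} \to |V|$ such that $(u_i \circ F,f_i)$ maps into $\sI_V$ and
\[
\deg u_i^*\sO(1) \le c_0h_i/q_i=o(h_i).
\]
The fibers of $\sI_V \to |V|$ have dimension at most one.
Hence the curves $f_i(C_i)$ form a Frobenius sequence, which contradicts Theorem \ref{frob seq}.
\end{proof}

For the converse direction, we adapt the graphs of Frobenius to curves which need not be defined over a finite field.

\begin{prop}\label{converse}
If $U$ is dominated by a product, then it does not satisfy the Lang--Vojta bound.
\end{prop}

\begin{proof}
Let $\Phi \colon B_1 \times B_2 \to U$ be dominant.
Let $\overline{B}_j$ be the smooth completion of $B_j$, with function field $K_j$ and genus $g_j$, and set $n_j:=\#(\overline{B}_j \setminus B_j)$.
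Choose a finite separable morphism $t_j \colon \overline{B}_j \to \PP^1$, and let $d_j$ be its degree.
For a power $q$ of $p$, let $C_q$ be the normalization of an irreducible component of the curve $t_2=t_1^q$ in $\overline{B}_1 \times \overline{B}_2$.

The field $k(C_q)$ is a compositum of $K_1$ and $K_2$.
It has degree at most $d_2$ over $K_1$ and at most $d_1$ over $K_2(t_1)$.
The extension $K_2(t_1)/K_2$ is purely inseparable of degree $q$, so $K_2(t_1)$ has genus $g_2$.
Castelnuovo's inequality (\cite[Theorem 3.11.3]{Sti}) gives
\[
g(C_q) \le d_2g_1+d_1g_2+d_1d_2.
\]
Moreover, at most $d_2n_1+d_1n_2$ points of $C_q$ map outside $B_1 \times B_2$.

The function $t_2$ has degree at least $q$ on $C_q$.
Hence the image of $C_q$ meets any given dense open subset of $B_1 \times B_2$ for $q \gg 0$.
For such $q$, the morphism $\Phi$ maps $C_q$ onto a curve $\Gamma_q \subseteq X$ with degree at most $\deg \Phi$.
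The bounds above show that $\chi^+(\Gamma_q)$ is bounded.
On the other hand, the pullback of $H$ to the closure of the graph of $\Phi$ is big.
Lemma \ref{degree} (1), applied to $t_2$, gives a constant $c$ with $q \le c\,(H \cdot \Gamma_q)$ for $q \gg 0$.
Thus $H \cdot \Gamma_q$ is unbounded.
\end{proof}

\begin{thm}[Main Theorem]\label{main}
Assume that $D$ is large.
Then $U$ satisfies the Lang--Vojta bound if and only if it is not dominated by a product.
\end{thm}

\begin{proof}
One implication is Proposition \ref{converse}.
Assume that $U$ is not dominated by a product, and let $L$, $N$, $\delta$ and $\fB$ be as in Lemma \ref{large bases}.
Since $L$ is big, $aL-H$ is linearly equivalent to an effective divisor for some integer $a>0$.
Hence
\[
H \cdot \Gamma \le a\,(L \cdot \Gamma)
\]
for all but finitely many curves $\Gamma$.
In particular, $U$ contains only finitely many complete curves, and Theorem \ref{subspace} applies to $V:=H^0(X,L)$.

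For all but finitely many curves $\Gamma$ meeting $U$, the normalization $f$ is admissible.
Taking $S:=f^{-1}(D)$, we obtain from Lemma \ref{large bases} and Theorem \ref{subspace} that
\[
(N+\delta)(L \cdot \Gamma) \le m_S(f) \le N(L \cdot \Gamma)+c\,\chi^+(\Gamma).
\]
Thus $H \cdot \Gamma \le (ac/\delta)\chi^+(\Gamma)$ with finitely many exceptions.
Since $\chi^+ \ge 1$, we can include the exceptions by enlarging the constant.
\end{proof}

\begin{prop}\label{criterion}
Let $X$ and $D_1, \dots, D_r$ be as in Theorem \ref{intro ample}, and $D:=\bigcup_i D_i$.
Then $U$ is not dominated by a product.
\end{prop}

\begin{proof}
Suppose that $\Phi \colon B_1 \times B_2 \to U$ is dominant, and let $P$ be the product of the smooth completions of $B_1$ and $B_2$.
By a \emph{fiber} we mean a closed fiber of one of the two projections of $P$.
Let $\mu \colon \widetilde{P} \to P$ be a composite of point blow-ups such that $\Phi$ extends to a morphism $\widetilde{\Phi} \colon \widetilde{P} \to X$.
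We may assume that $\mu$ is an isomorphism over the domain of definition of $P \dashrightarrow X$.
Every component of $\widetilde{\Phi}^*D_i$ is $\mu$-exceptional or is the strict transform of a fiber.

\smallskip
{\bf Step 1.}
Let $z \in P$ be a point of indeterminacy.
We show that $r=4$ and that both fibers through $z$ are contracted to points of $X$.

Some curve $E \subseteq \mu^{-1}(z)$ is not contracted by $\widetilde{\Phi}$, and then $\widetilde{\Phi}^*D_i \cdot E>0$ for all $i$.
Write $\widetilde{\Phi}^*D_i=R+G$, where $R$ is the part supported on $\mu^{-1}(z)$.
If $G$ were disjoint from $\mu^{-1}(z)$, we would have $R^2=R \cdot \widetilde{\Phi}^*D_i \ge 0$.
Negative definiteness would give $R=0$, and hence $\widetilde{\Phi}^*D_i \cdot E=0$.
So $G$ contains the strict transform of one of the two fibers through $z$.

Thus each $D_i$ contains the image of one of these two fibers.
By general position, each image lies in at most two of the $D_i$.
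It follows that $r=4$ and that each image lies in exactly two of them.
The intersection of two of the $D_i$ is finite by Proposition \ref{four ample}, so both images are points.

\smallskip
{\bf Step 2.}
No $\mu$-exceptional curve dominates a component of $D$.
Indeed, if $r \ge 5$, then there is no such curve by Step 1.
If $r=4$, then these curves are rational and the components of $D$ are not.
Hence every component of $\widetilde{\Phi}^*D_i$ which is not contracted by $\widetilde{\Phi}$ is the strict transform of a fiber.
By Step 1, this fiber contains no point of indeterminacy, so its strict transform is its total transform.

The fibers have only two numerical classes, while the $D_i$ span a space of dimension at least three.
So there is a numerically non-trivial $\R$-divisor $\Delta=\sum x_iD_i$ such that $\widetilde{\Phi}^*\Delta$ has degree zero on the total transform of every fiber.
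It also has degree zero on every curve contracted by $\widetilde{\Phi}$.
Therefore
\[
\deg \widetilde{\Phi} \cdot (\Delta \cdot D_i)=\widetilde{\Phi}^*\Delta \cdot \widetilde{\Phi}^*D_i=0
\]
for all $i$.
In particular $\Delta^2=\Delta \cdot D_1=0$, which contradicts the Hodge index theorem.
\end{proof}

\begin{cor}[Theorem \ref{intro ample}]\label{ample LV}
Let $X$ be smooth and $D$ be the union of $r \ge 4$ effective ample divisors in general position.
Then $U$ satisfies the Lang--Vojta bound if and only if it is not dominated by a product.
In particular, the bound holds under the assumptions of Theorem \ref{intro ample}.
\end{cor}

\begin{proof}
Combine Proposition \ref{four ample}, Theorem \ref{main} and Proposition \ref{criterion}.
\end{proof}

\begin{cor}[Theorem \ref{intro integral}]\label{integral}
Let $k=\overline{\F}_p$ and assume that $D$ is large.
Let $U_0$ be a model of $U$ over a finite field $\F$.
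Then the following are equivalent.
\begin{enumerate}
\item $U$ is dominated by a product.
\item There are a global function field $K \supseteq \F$ and a non-empty finite set $S$ of places of $K$ such that $U_0(\sO_{K,S})$ is Zariski dense in $U_{0,K}$.
\end{enumerate}
\end{cor}

\begin{proof}
Both conditions are unchanged by a finite extension of $\F$.
We may therefore assume that $X$, $H$ and the inclusion $U \subseteq X$ are defined over $\F$.

Assume (1).
After enlarging $\F$, a dominant morphism $B_1 \times B_2 \to U$ is defined over $\F$.
Choose $K$ and $S$ such that each $B_j$ has a non-constant $\sO_{K,S}$-point.
Its images under the powers of the Frobenius endomorphism of $B_j$ over $\F$ are distinct, so $B_j(\sO_{K,S})$ is infinite.
The product of these two sets is dense in $(B_1 \times B_2)_K$, and (2) follows.

Assume that (1) fails, and fix $K$ and $S$.
Let $\F'$ be the field of constants of $K$, and $C$ be the curve over $k$ with function field $K \otimes_{\F'} k$.
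A point of $U_0(\sO_{K,S})$ gives a morphism $C \to X$ defined over $\F'$, and only points above $S$ can map into $D$.
Its image is either an $\F'$-rational point or a curve $\Gamma$ defined over $\F'$ with $\chi^+(\Gamma)$ bounded in terms of $K$ and $S$.
By Theorem \ref{main}, the degree of $\Gamma$ is bounded.
There are only finitely many curves of bounded degree on $X$ defined over the finite field $\F'$.
Hence all these images lie in a single proper closed subset defined over $\F'$, and (2) fails.
\end{proof}

Proposition \ref{relation} is valid, with the same proof, in every dimension.
Theorem \ref{frob seq}, by contrast, uses that the members of $|V|$ are curves and that all their parameters are $q$-th powers.
This leaves the following problem.

\begin{ques}\label{final}
Does Corollary \ref{integral} extend to surfaces over a global function field which are not defined over the constant field, with products of constant curves as the only obstruction?
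What are the obstructions for complements of many ample divisors in higher dimension?
\end{ques}

\begin{thebibliography}{RTW21}

\bibitem[Aut09]{Aut}
P.~Autissier, G\'eom\'etrie, points entiers et courbes enti\`eres, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 221--239.

\bibitem[Bil08]{Bil}
Yu.~Bilu, The many faces of the subspace theorem, S\'eminaire Bourbaki, Exp. 967, Ast\'erisque \textbf{317} (2008), 1--38.

\bibitem[CZ04]{CZ04}
P.~Corvaja and U.~Zannier, On integral points on surfaces, Ann. of Math. (2) \textbf{160} (2004), 705--726.

\bibitem[CZ13]{CZ13}
P.~Corvaja and U.~Zannier, Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields, J. Eur. Math. Soc. \textbf{15} (2013), 1927--1942.

\bibitem[DM69]{DM}
P.~Deligne and D.~Mumford, The irreducibility of the space of curves of given genus, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{36} (1969), 75--109.

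\bibitem[GV87]{GV}
A.~Garc\'ia and J.~F.~Voloch, Wronskians and linear independence in fields of prime characteristic, Manuscripta Math. \textbf{59} (1987), 457--469.

\bibitem[GR18]{GR}
H.~Gillet and D.~R\"ossler, Rational points of varieties with ample cotangent bundle over function fields, Math. Ann. \textbf{371} (2018), 1137--1162.

\bibitem[Har77]{Har}
R.~Hartshorne, \emph{Algebraic Geometry}, Grad. Texts in Math. 52, Springer, New York, 1977.

\bibitem[Hru96]{Hru}
E.~Hrushovski, The Mordell--Lang conjecture for function fields, J. Amer. Math. Soc. \textbf{9} (1996), 667--690.

\bibitem[Kee99]{Kee}
S.~Keel, Basepoint freeness for nef and big line bundles in positive characteristic, Ann. of Math. (2) \textbf{149} (1999), 253--286.

\bibitem[Knu83]{Knu}
F.~F.~Knudsen, The projectivity of the moduli space of stable curves, II and III, Math. Scand. \textbf{52} (1983), 161--199 and 200--212.

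\bibitem[Lev09]{Lev}
A.~Levin, Generalizations of Siegel's and Picard's theorems, Ann. of Math. (2) \textbf{170} (2009), 609--655.

\bibitem[Mah49]{Mah}
K.~Mahler, On a theorem of Liouville in fields of positive characteristic, Canad. J. Math. \textbf{1} (1949), 397--400.

\bibitem[RTW21]{RTW}
E.~Rousseau, A.~Turchet and J.~T.-Y.~Wang, Nonspecial varieties and generalised Lang--Vojta conjectures, Forum Math. Sigma \textbf{9} (2021), e11.

\bibitem[Sam66]{Sam}
P.~Samuel, Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{29} (1966), 55--62.

\bibitem[Sch96]{Sch}
C.~Schoen, Varieties dominated by product varieties, Internat. J. Math. \textbf{7} (1996), 541--571.

\bibitem[Sti09]{Sti}
H.~Stichtenoth, \emph{Algebraic Function Fields and Codes}, 2nd ed., Grad. Texts in Math. 254, Springer, Berlin, 2009.

\bibitem[Szp81]{Szp}
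L.~Szpiro, Propri\'et\'es num\'eriques du faisceau dualisant relatif, Ast\'erisque \textbf{86} (1981), 44--78.

\bibitem[Wan99]{Wan99}
J.~T.-Y.~Wang, A note on Wronskians and the ABC theorem in function fields of prime characteristic, Manuscripta Math. \textbf{98} (1999), 255--264.

\bibitem[Wan04]{Wan04}
J.~T.-Y.~Wang, An effective Schmidt's subspace theorem over function fields, Math. Z. \textbf{246} (2004), 811--844.

\end{thebibliography}

\end{document}
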